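\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bfe}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\omg}{\omega}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}

\begin{document}

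\title{Stability and collisions of vortex dipoles without sign condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two global-in-time results on interacting vortex dipoles of arbitrary signs for the 2D Euler equations on the half-plane. First, every finite train of strictly energy-maximizing dipoles, well separated and ordered by velocity, is stable under bounded perturbations of either sign that are small in $L^1$. The same proof gives stability of trains of Hill's vortices for one-signed axisymmetric flows, and for rings of mixed sign as long as the second radial moment stays bounded. Second, concentrated dipoles follow the point vortex dynamics for all time along every scattering orbit. In particular, two concentrated dipoles of comparable but unequal strengths survive a generic head-on collision and recover their widths and speeds. The proofs use balance laws localized around each vortex, and the fact that a fluid particle can pass a given vortex only once.
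\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of solutions to
\begin{equation}\label{eq:Euler}
\rd_t q+u\cdot\nb q=0,\qquad u=x_2^{-k}(\rd_2\psi,-\rd_1\psi),\qquad -\nb\cdot(x_2^{-k}\nb\psi)=x_2^kq
\end{equation}
in $\bbR^2_+=\{x_2>0\}$, where $k\in\{0,1\}$ and $\psi$ vanishes on the boundary. For $k=0$ these are the planar Euler equations with vorticity $q=\omg$, and a vortex in $\bbR^2_+$ forms a \emph{dipole} with its mirror image. For $k=1$ they are the axisymmetric Euler equations without swirl, with $(x_1,x_2)=(z,r)$ and $q=\omg_\theta/r$, and a vortex in $\bbR^2_+$ is a \emph{ring}.

The flow preserves the measure $dm=x_2^k\,dx$, and $\nrm{\cdot}_p$ denotes the norm of $L^p(dm)$. We always take $q_0\in L^1\cap L^\infty$, and if $k=1$ also $x_2q_0\in L^\infty$ and $x_2^2q_0\in L^1$. There is then a unique global solution, transported by the flow of its continuous velocity \cite{Yud,Dan}. The energy and the impulse are
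\[
E[q]=\frac12\int q\psi\,dm,\qquad P[q]=\int hq\,dm,\qquad\text{where } h(x)=\frac{x_2^{k+1}}{k+1}.
\]

The variational stability theory of dipoles and rings \cite{BNL,AC,Choi} requires $q\ge0$, since only then does $P$ control a norm. Abe, Choi, Jeong and Qin \cite{ACJQ} removed this condition for a single Lamb dipole. As further goals they named general dipoles, several dipoles of mixed signs, and vortex rings. They also listed the collision of Lamb dipoles of comparable but unequal sizes as an open problem.

Here we carry out this program for dipoles, and for rings of one sign. For rings of mixed sign our result is conditional. We also describe collisions for all time when the dipoles have concentrated cores.

\subsection{Traveling waves and main results}

Let $\bar q\ge0$ be bounded, compactly supported and nonzero, and suppose that $\bar q(x-ct\bfe_1)$ solves \eqref{eq:Euler} for some $c>0$. Write $f\preceq\bar q$ if
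\[
f\ge0\qquad\text{and}\qquad \int(f-s)_+\,dm\le\int(\bar q-s)_+\,dm\quad\text{for all }s\ge0 .
\]
This implies $\nrm f_p\le\nrm{\bar q}_p$ for $1\le p\le\infty$. We call $\bar q$ a \emph{strict maximizer} if, for some $\eps_*>0$, every compactly supported $f\preceq\bar q$ with
\[
\nrm{f-\bar q}_1\le\eps_*,\qquad P[f]=P[\bar q],\qquad E[f]\ge E[\bar q]
\]
is an $x_1$-translate of $\bar q$. The following waves are strict maximizers, because each is the unique solution, up to translation, of a larger maximization problem.
\begin{itemize}
\item Lamb dipoles maximize $E$ among nonnegative functions with given impulse and $L^2$ bound \cite[Proposition 1.3]{ACJQ}.
\item Hill's vortices maximize $E$ among nonnegative functions with given impulse and $L^\infty$ bound; see \cite{Bur} and \cite[Theorem 1.5]{AW}.
\item The near-Lamb and the large-impulse dipoles of \cite[Theorem 1.3]{AJQZ} maximize $E-\frac1{2\lambda}\nrm{\cdot}_2^2$ among nonnegative functions with given impulse and $L^1$ bound.
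\end{itemize}
The wave $-\bar q$ travels with velocity $-c$.

\begin{theorem}[Stability of wave trains]\label{thm:train}
Let $\bar q_1,\dots,\bar q_N$ be strict maximizers and $\sigma_j\in\{\pm1\}$. Assume that the velocities $c_j$ of the waves $\sigma_j\bar q_j$ satisfy $c_1<\dots<c_N$. For any $A,\eps>0$ there is $\delta>0$ with the following property. Suppose that
\[
a_{j+1}-a_j\ge\delta^{-1},\qquad \nrm{q_0}_\infty\le A,\qquad \Big\Vert q_0-\sum_j\sigma_j\bar q_j(\cdot-a_j\bfe_1)\Big\Vert_1\le\delta .
\]
Then there are $C^1$ functions $p_j$ with $p_j(0)=a_j$ such that
\begin{equation}\label{eq:train}
\Big\Vert q(t)-\sum_j\sigma_j\bar q_j(\cdot-p_j(t)\bfe_1)\Big\Vert_1+\max_j|\dot p_j(t)-c_j|\le\eps
\end{equation}
holds
\begin{enumerate}
\item[(i)] for all $t\ge0$, if $k=0$;
\item[(ii)] on every interval $[0,T]$ on which $\nrm{x_2^2q(t)}_1\le A$, if $k=1$. In particular it holds for all $t\geq0$ if $q_0\ge0$ and $\nrm{x_2^2q_0}_1\le A$.
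\end{enumerate}
\end{theorem}

The ordering of the velocities rules out collisions. To treat these, take $k=0$ and let $K$ be the Biot--Savart kernel of the half-plane. The point vortex system with circulations $\Gamma_j\neq0$ is
\begin{equation}\label{eq:PV}
\dot Z_j=V_j(Z):=\frac{\Gamma_j}{4\pi Z_{j,2}}\bfe_1+\sum_{i\ne j}\Gamma_iK(Z_j,Z_i),\qquad 1\le j\le N.
\end{equation}
A solution on $[0,\infty)$ is a \emph{scattering orbit} if, as $t\to\infty$, all mutual distances tend to infinity, the heights $Z_{j,2}$ converge to limits $y_j\in(0,\infty)$, and the velocities $c_j=\Gamma_j/(4\pi y_j)$ are distinct. The vortices may interact in any way before they separate.

Let $f^*$ be the symmetric decreasing rearrangement of $f\ge0$, and define the self-energy
\[
\calS[f]=\frac1{4\pi}\iint\log\frac1{|x-y|}\,f(x)f(y)\,dx\,dy .
\]
Given $A\ge1$, an \emph{$\eps$-core} of mass $\Gamma>0$ at $z$ is a function $\theta$ supported in $B(z,A\eps)$ with
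\[
0\le\theta\le A\eps^{-2},\qquad\int\theta=\Gamma,\qquad\int(x-z)\theta=0,\qquad\calS[\theta^*]-\calS[\theta]\le A\eps^2 .
\]
Any bounded, compactly supported, radially nonincreasing profile gives $\eps$-cores by scaling. So do the exact traveling dipoles of \cite{AJQZ} at large impulse. For these, the bounds on size and support are in \cite[Theorem 1.6]{AJQZ}, and the last condition follows from $E[\theta]\ge E[\theta^*(\cdot-z)]$ by expanding the image part of the Green function.

\begin{theorem}[Point vortex dynamics for all time]\label{thm:scatter}
Let $Z$ be a scattering orbit, $\sigma_j=\operatorname{sgn}\Gamma_j$ and $A\ge1$. There are $\kappa,\eps_0,C>0$ such that the following holds for $0<\eps\le\eps_0$. Let $\theta_j^0$ be an $\eps$-core of mass $|\Gamma_j|$ at $Z_j(0)$, with rearrangement $\theta_j^*$, and let
\[
\nrm{\omg_0}_\infty\le A\eps^{-2},\qquad\Big\Vert\omg_0-\sum_j\sigma_j\theta_j^0\Big\Vert_1\le\kappa\eps^2 .
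\]
Then there are $C^1$ curves $X_j$ with $|X_j(0)-Z_j(0)|\le C\eps^2$ such that, for all $t\ge0$,
\begin{gather}
|\dot X_j(t)-\dot Z_j(t)|+|X_{j,2}(t)-Z_{j,2}(t)|\le C\eps^2,\label{eq:sc-a}\\
\int\min\Big\{1,\min_j|x-X_j(t)|^2\Big\}\,|\omg(t,x)|\,dx\le C\eps^2,\label{eq:sc-b}\\
\inf_{z_1,\dots,z_N}\Big\Vert\omg(t)-\sum_j\sigma_j\theta_j^*(\cdot-z_j)\Big\Vert_1\le C\eps|\log\eps|^{1/2}.\label{eq:sc-c}
\end{gather}
\end{theorem}

\begin{corollary}[Head-on collisions]\label{cor:headon}
Let $\Gamma_1>0>\Gamma_2$ and $|\Gamma_1|\ne|\Gamma_2|$. For almost every pair of heights $(y_1,y_2)$ there is a solution $Z$ of \eqref{eq:PV} on $\bbR$ with $Z_{1,1}-Z_{2,1}\to\pm\infty$ and $Z_{j,2}\to y_j$ as $t\to\pm\infty$. For this orbit, with any choice of time origin, Theorem \ref{thm:scatter} holds for all $t\in\bbR$. Thus the two Euler dipoles come from infinity, pass through one another, and separate forever, with
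\[
\limsup_{t\to\pm\infty}\Big(|X_{j,2}(t)-y_j|+\Big|\dot X_j(t)-\frac{\Gamma_j}{4\pi y_j}\bfe_1\Big|\Big)\le C\eps^2 .
\]
\end{corollary}

\subsection{Comparison with earlier stability results}

For one Lamb dipole, Theorem \ref{thm:train} gives the $L^1\cap L^2$ stability of \cite{ACJQ}, without the weighted assumptions made there. For several Lamb dipoles and $\omg_0\ge0$, stability is due to Abe, Jeong and Yao \cite{AJY}. Two waves moving apart were treated under an additional odd symmetry in $x_1$ and a sign condition in each quadrant, by Choi, Jeong and Yao \cite{CJY} for Lamb dipoles and by Sim \cite{Sim} for Hill's vortices. We know of no earlier all-time stability result for oppositely moving dipoles without that symmetry, or for two rings moving in the same direction.

The arguments of \cite{ACJQ,AJY} use the explicit Lamb dipole and its sharp energy inequality. We use neither a formula for the waves nor a quantitative coercivity estimate.

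\subsection{Proof strategy}

\emph{A localized impulse and energy.} In the frame of one wave we introduce the weight $\phi=\min\{1,(R/|x|)^{k+3/2}\}$. We weight the impulse by $\phi(x)$ and the energy kernel by $\min\{\phi(x),\phi(y)\}$. The exponent lies between two thresholds. It exceeds $k+1$, so a particle that passes at any height causes a bounded change. It is less than $k+2$, so the strain from the distant wake is weaker than the flux through the weight. Proposition \ref{prop:flux} shows that every error term is a small multiple of the impulse flux. Hence a wave that sheds vorticity loses impulse, and loses far less energy. A maximizer cannot do this to any significant extent. Comparing the two fluxes is the ``energy trapping'' idea of \cite{AJY}. The use of almost monotone weighted quantities follows Martel, Merle and Tsai \cite{MMT}.

\smallskip
\emph{Each particle passes once.} Vorticity that does not belong to the wave has a flux of uncontrolled sign. As in \cite{AJY,ACJQ}, we integrate this flux along trajectories. Each trajectory contributes a bounded amount, so only the total mass that reaches the wave matters. This mass comes from the initial perturbation and from the waves ahead. The problem is therefore triangular, and we solve it starting from the fastest wave in each direction.

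\smallskip
\emph{Collisions.} A concentrated core has vorticity of size $\eps^{-2}$. Debris of mass $\eps^2$ can therefore move as fast as the dipoles and meet them repeatedly. We show that the self-energy of each core is conserved up to $O(\eps^2)$ for all time. Removing mass from a core costs $|\log\eps|$ per unit mass, and this logarithm keeps the debris below the dangerous level. Concentration through the logarithmic energy goes back to Turkington \cite{Tur}, and Meyer \cite{Mey} used energy deficits for several vortices.

\subsection{Related works}

Min \cite{Min} controls two identical Lamb dipoles as they approach head-on, while they are still far apart, and shows that the outcome does not converge to a Lamb dipole.

Marchioro and Pulvirenti \cite{MP} justified the point vortex model on bounded time intervals. The time of validity was extended to order $|\log\eps|$ in \cite{BM}, and to much longer finite times for nearly radial cores in \cite{Mey}. All-time results cover one vortex in a quadrant \cite{CJY}, one thin ring \cite{GJZ}, three self-similarly expanding patches \cite{Zb}, and one or two vortices near an equilibrium in a bounded domain \cite{CW}. Particular solutions with two receding dipoles are constructed in \cite{DDMP}. Theorem \ref{thm:scatter} allows any number of vortices, of any signs, far from equilibrium. For nonnegative vorticity, a conditional decomposition into packets with different speeds was obtained in \cite{ILL}. The motion of two point vortices in the half-plane is studied in \cite{Yang}.

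\subsection{Open problems}
\begin{enumerate}
\item We could not remove the moment bound in Theorem \ref{thm:train}(ii) for mixed signs. Rings of opposite signs can expand and accelerate without bound \cite{Rings}. A small perturbation might thus overtake Hill's vortex and meet it infinitely often.
\item Collisions of Lamb dipoles themselves, which are not concentrated, remain open.
\item Theorem \ref{thm:scatter} does not cover bound motions such as leapfrogging, or pairs of vortices that leave the boundary.
\end{enumerate}

\subsection{Notation}
We write $\bar y=(y_1,-y_2)$, $B_R=\{x\in\bbR^2_+:|x|\le R\}$ and $\jt=1+t$. Spatial integrals are over $\bbR^2_+$ and with respect to $m$, unless indicated otherwise. By \emph{reflection} we mean the symmetry $q(t,x)\mapsto-q(t,-x_1,x_2)$ of \eqref{eq:Euler}. It exchanges right-moving and left-moving waves.

\subsection{Organization of the paper}
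Section \ref{sec:prelim} contains kernel bounds, two variational lemmas and the estimate for trajectories. Section \ref{sec:flux} proves the localized balance laws. Theorem \ref{thm:train} is proved in Section \ref{sec:train}. Theorem \ref{thm:scatter} and its corollary are proved in Section \ref{sec:coll}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bounds for the kernels}

We have $\psi=G[q]:=\int G(\cdot,y)q(y)$, where $G=(x_2y_2)^{k+1}\calN$ and
\[
\calN(x,y)=\frac1{2\pi}\int_0^\pi\frac{\sin^{k+1}\vartheta}{D^{k+2}}\,d\vartheta,\qquad D^2=|x-y|^2+2x_2y_2(1-\cos\vartheta).
\]
For $k=0$ this says $G=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|}$. For $k=1$ it is the usual formula $G=\frac{x_2y_2}{2\pi}\int_0^\pi D^{-1}\cos\vartheta\,d\vartheta$ after an integration by parts. The kernel $G$ is positive and symmetric, and $\rd_{x_1}G$ is antisymmetric. The velocity is $u=K[q]:=\int K(\cdot,y)q(y)$, with
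\begin{equation}\label{eq:K}
K=x_2^{-k}(\rd_{x_2}G,-\rd_{x_1}G)=y_2^{k+1}\big((k+1)\calN+x_2\rd_{x_2}\calN,\,-x_2\rd_{x_1}\calN\big).
\end{equation}
In particular $K_2(0,y)=0$. Set
\[
\calK(x,y)=\frac{y_2^{k+1}}{|x-y||x-\bar y|^{k+1}}\le\frac1{|x-y|},\qquad
\calU[f](x)=\int\Big(\calK(x,y)+\frac1{|x-\bar y|}\Big)|f(y)|\,dm(y).
\]

\begin{lemma}\label{lem:kernel}
With an absolute constant $C$,
\begin{align}
G(x,y)/h(x)+|K(x,y)|&\le C\calK(x,y),\label{eq:ker1}\\
|K(x,y)-K(0,y)|&\le C\frac{|x|}{|y|}\calK(x,y)\qquad\text{if }|x|\le|y|,\label{eq:ker2}\\
\nrm{\calU[f]}_\infty&\le Cs\nrm f_\infty+Cs^{-1}\nrm{(1+x_2^k)f}_1\qquad\text{if }0<s\le1.\label{eq:ker3}
\end{align}
\end{lemma}

For $k=1$, \eqref{eq:ker3} is a form of the velocity bound of Feng and \v Sver\'ak \cite{FS}.

\begin{proof}
Write $d=|x-y|$ and $\bar d=|x-\bar y|$. Since $D$ is the distance from $(x_1,x_2,0)$ to $(y_1,y_2\cos\vartheta,y_2\sin\vartheta)$, we have $|\nb_x^nD^{-k-2}|\le C_nD^{-k-2-n}$. Distinguishing $d^2\ge x_2y_2$ from $d^2<x_2y_2$ gives $C^{-1}(d+\bar d\vartheta)\le D\le\bar d$. Hence
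\[
\calN+\bar d\,|\nb_x\calN|\le C\bar d\int_0^\pi\frac{\vartheta^{k+1}\,d\vartheta}{(d+\bar d\vartheta)^{k+3}}\le\frac C{d\,\bar d^{k+1}} .
\]
With \eqref{eq:K}, this gives \eqref{eq:ker1}.

If $|x|\le|y|$, then $\calK(0,y)\le C\calK(x,y)$. So \eqref{eq:ker2} follows from \eqref{eq:ker1} when $|x|\ge|y|/2$. When $|x|\le|y|/2$ we have $D\ge|y|/2$, and \eqref{eq:ker2} follows from $|\nb_xK|\le Cy_2^{k+1}|y|^{-k-3}$.

For the kernel $1/\bar d$, and for $\calK$ when $k=0$, \eqref{eq:ker3} follows by splitting the integral at distance $s$. Consider $\calK$ when $k=1$. Where $d>s/y_2$ we have $\calK\le y_2/s$. It remains to show that $\int_{\{d\le s/y_2\}}\calK\,y_2\,dy\le Cs$. On the part where $d\le y_2/2$, the heights $x_2,y_2$ are comparable, and the integral is at most $Cx_2\int_{\{d\le Cs/x_2\}}d^{-1}dy\le Cs$. On the other part $y_2^2<2s$ and $\bar d\le5d$, so the integral is at most $C\int_{\{y_2^2<2s\}}y_2^3\,\bar d^{-3}dy\le Cs$.
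\end{proof}

\subsection{Variational principle with loss of impulse}

\begin{lemma}\label{lem:var}
Let $\bar q$ be a strict maximizer with speed $c$, supported in $B_R$. There is $\eps_1>0$ with the following property. For every $\eps'>0$ there is $\nu>0$ such that, if $f\preceq\bar q$ is supported in $B_R$, $\nrm{f-\bar q}_1\le\eps_1$, and
\[
P[f]\le P[\bar q]-I+\nu,\qquad E[f]\ge E[\bar q]-\tfrac c4I-\nu\qquad\text{for some }I\ge0,
\]
then $\inf_s\nrm{f-\bar q(\cdot-s\bfe_1)}_1\le\eps'$.
\end{lemma}

\begin{proof}
Since $\rd_1\bar q\not\equiv0$, there is $\varphi\in C_c^\infty(\bbR^2_+)$ such that $\xi=x_2^{-k}(\rd_2\varphi,-\rd_1\varphi)$ satisfies $\int\bar q\,\xi\cdot\nb h=1$. Testing the traveling wave equation with $\varphi$ gives $\int\bar q\,\xi\cdot\nb(G[\bar q]-ch)=0$. Hence $\int\bar q\,\xi\cdot\nb G[\bar q]=c$.

Let $f\preceq\bar q$ be supported in $B_R$, and let $f_s$ be its transport by $\xi$ for time $s$. This flow preserves $m$, so $f_s\preceq\bar q$. Moreover
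\[
\tfrac d{ds}P[f_s]=\int f_s\,\xi\cdot\nb h,\qquad \tfrac d{ds}E[f_s]=\int f_s\,\xi\cdot\nb G[f_s].
\]
By Lemma \ref{lem:kernel}, these expressions are $L^1$-continuous on uniformly bounded functions with a common compact support. So there are $s_0,\eps_1>0$ such that, for $\nrm{f-\bar q}_1\le\eps_1$ and $0\le s\le s_0$,
\[
\nrm{f_s-\bar q}_1\le\eps_*,\qquad\tfrac d{ds}P[f_s]\ge\tfrac12,\qquad\tfrac d{ds}E[f_s]\ge\tfrac c2\tfrac d{ds}P[f_s],\qquad P[\bar q]-P[f]\le\tfrac{s_0}2 .
\]
If $P[f]\le P[\bar q]$, then $P[f_s]=P[\bar q]$ for some $s\in[0,s_0]$. For this $s$ we have $E[f_s]\le E[\bar q]$. Therefore
\begin{equation}\label{eq:slope}
E[f]\le E[\bar q]-\tfrac c2\big(P[\bar q]-P[f]\big).
\end{equation}

Now let $f_n,I_n$ satisfy the hypotheses with $\nu_n\to0$. Along a subsequence, $I_n\to I$ and $f_n\rightharpoonup f$ in $L^2$. By convexity, $f\preceq\bar q$ and $\nrm{f-\bar q}_1\le\eps_1$. The functions $G[f_n]$ are bounded and equi-Lipschitz on $B_R$, so $E[f_n]\to E[f]$. Thus $P[f]\le P[\bar q]-I$ and $E[f]\ge E[\bar q]-\frac c4I$. By \eqref{eq:slope}, $I=0$, $P[f]=P[\bar q]$ and $E[f]=E[\bar q]$. So $f$ is a translate of $\bar q$. Since $\nrm{f_n}_2\le\nrm{\bar q}_2=\nrm f_2$, the convergence is strong in $L^2$, and hence in $L^1$.
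\end{proof}

\subsection{Self-energy of a concentrated vortex}
Here $k=0$ and $\Lambda=|\log\eps|$.

\begin{lemma}\label{lem:tail}
Given $A$ and $\Gamma>0$, there is $M\ge2$ such that the following holds for small $\eps$. Let $\theta$ be an $\eps$-core of mass $\Gamma$. Let $f\ge0$ have compact support, with $f^*\le\theta^*$ and $\calD:=\calS[\theta^*]-\calS[f]\le1$. Then there is $x_0$ with $\int_{B(x_0,M\eps)}f\ge\Gamma/2$ and
\[
\Lambda\Big(\Gamma-\int f\Big)+\int_{\{|x-x_0|>M\eps\}}f\log\frac{|x-x_0|}\eps\le M\calD .
\]
\end{lemma}

\begin{proof}
Put $F(x)=\eps^2f(\eps x)$, $Q(x)=\eps^2\theta^*(\eps x)$ and $n=\Gamma-\int F\ge0$. Then $0\le F,Q\le A$, the support of $Q$ lies in $B(0,A)$, and
\begin{equation}\label{eq:tail1}
\calD\ge\frac{\Lambda\Gamma}{4\pi}n+\calS[Q]-\calS[F].
\end{equation}
We have $\int\log_+\frac1{|x-y|}F(y)\,dy\le C$ and $|\calS[Q]|\le C$. So \eqref{eq:tail1} gives $n\le C/\Lambda\le\Gamma/4$ and $\iint\log_+|x-y|\,F(x)F(y)\le C$. Hence $\int\log_+|x_0-y|\,F(y)\,dy\le C$ for some $x_0$, and $F$ has mass at least $\Gamma/2$ in $B(x_0,M_0)$ for some $M_0=M_0(A,\Gamma)\ge1$.

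For $M\ge2M_0$ write $F=F_1+F_2$ with $F_1=F\one_{B(x_0,M)}$. The Riesz rearrangement inequality and $F_1^*\le Q$ give
\[
\calS[F_1]\le\calS[F_1^*]\le\calS[Q]+C\Big(n+\int F_2\Big).
\]
If $|x-x_0|>M$ and $y\in B(x_0,M_0)$, then $|x-y|\ge|x-x_0|/2\geq1$. Therefore
\[
\calS[F]-\calS[F_1]=\frac1{4\pi}\iint\log\frac1{|x-y|}F_2(x)(F+F_1)(y)\le\int F_2\Big(C-\frac\Gamma{4\pi}\log|x-x_0|\Big).
\]
These constants do not depend on $M$. Insert both bounds in \eqref{eq:tail1}, take $M$ and $\Lambda$ large, and undo the scaling.
\end{proof}

\subsection{Particle trajectories}\label{subsec:traj}

Fix nonzero numbers $c_1<\dots<c_N$, and let $\gamma$ be the smallest of the numbers $|c_j|$ and $c_{j+1}-c_j$. Let $\eta\le\gamma/100$, $R_1\ge1$ and $L\ge100R_1$. We call the flow \emph{separated} on $[0,T]$, with $C^1$ centers $p_j$, if
\begin{equation}\label{eq:sep}
p_{j+1}(0)-p_j(0)\ge L,\qquad|\dot p_j-c_j|\le\eta,\qquad|u(t,x)|\le\eta\ \text{ when }\min_j|x-p_j(t)\bfe_1|\ge R_1 .
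\end{equation}
Put $\ell(t)=(L+\gamma t)/10$. Then $\ell\ge10R_1$ and $p_{j+1}-p_j\ge9\ell$.

\begin{lemma}\label{lem:traj}
Let the flow be separated and $c_j>0$. Let $x(t)$ be a particle trajectory and $Y=x-p_j\bfe_1$.
\begin{enumerate}
\item[(a)] Suppose $|Y(0)|\le R_1$. At any time when $|Y|\ge7R_1$ we have $Y_1\le-|Y|/4$, and $|Y|>R_1$ at all later times.
\item[(b)] If $|x(0)-p_i(0)\bfe_1|\le R_1$ for some $i<j$, then $|Y|>\ell$ on $[0,T]$.
\item[(c)] Every trajectory satisfies $\int_0^T\one_{\{|Y|\ge7R_1\}}|Y|^{-3/2}\,dt\le C$, where $C$ depends only on $c_1,\dots,c_N$.
\end{enumerate}
The reflected statements hold if $c_j<0$.
\end{lemma}

\begin{proof}
The three lines $Y_1+Y_2=2R_1$, $Y_1=-R_1$ and $Y_1=-\ell(t)$ stay at distance at least $R_1$ from all centers. On them $|\dot Y+c_j\bfe_1|\le2\eta$. Hence each of the inequalities
\[
Y_1+Y_2<2R_1,\qquad Y_1<-R_1,\qquad Y_1<-\ell(t)
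\]
persists once it holds. The third gives (b). In case (a) the first holds at all times. If $Y_1>-|Y|/4$, then $Y_1+Y_2\ge|Y|/2$, and so $|Y|<4R_1$. Thus $|Y|\ge7R_1$ implies $Y_1\le-|Y|/4<-R_1$, and (a) follows.

For (c), take a smooth even function $\zeta$, nondecreasing on $[0,\infty)$, with $\zeta=0$ on $[0,2R_1]$ and $\zeta=1$ on $[3R_1,\infty)$. Define
\[
g(t,s)=\int_{-\infty}^s|s'|^{-3/2}\prod_{i=1}^N\zeta\big(s'+p_j(t)-p_i(t)\big)\,ds',\qquad\Theta(t)=g(t,Y_1)+g(t,Y_1+Y_2).
\]
Then $0\le g\le C$ and $|\rd_tg|\le C\ell^{-3/2}$. If the particle is within $R_1$ of a center, $\rd_sg$ vanishes at both arguments. Otherwise both arguments decrease at rate at least $\gamma/2$. If $7R_1\le|Y|\le\ell$, one argument has modulus in $[3R_1,2|Y|]$, and there $\rd_sg\ge(2|Y|)^{-3/2}$. Hence
\[
\dot\Theta\le-\tfrac\gamma6\one_{\{7R_1\le|Y|\le\ell\}}|Y|^{-3/2}+C\ell^{-3/2}.
\]
Integrate this inequality, and use $|Y|^{-3/2}\le\ell^{-3/2}$ when $|Y|>\ell$.
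\end{proof}

\section{Localized impulse and energy}\label{sec:flux}

Let $q$ be a solution on $[0,T]$ and $p\in C^1([0,T])$. In this section $x$ and $y$ are coordinates centered at $p(t)\bfe_1$, so that particles move with velocity $v=u-\dot p\,\bfe_1$. For $R\ge1$ put
\[
\phi(x)=\min\Big\{1,\Big(\frac R{|x|}\Big)^{k+3/2}\Big\},\qquad w(x)=|\nb\phi(x)|=\frac{(k+\frac32)R^{k+3/2}}{|x|^{k+5/2}}\one_{\{|x|>R\}},
\]
and define
\[
\calP(t)=\int\phi hq,\qquad\calE(t)=\frac12\iint\min\{\phi(x),\phi(y)\}\,G(x,y)\,q(x)q(y).
\]
We record that
\begin{equation}\label{eq:weights}
\phi h\le C_R(1+|x|)^{-1/2},\qquad wh\le C_R|x|^{-3/2}\one_{\{|x|>R\}} .
\end{equation}

\begin{proposition}\label{prop:flux}
Suppose $|\dot p|+\nrm q_1+\nrm{\calU[q]}_\infty\le B$ on $[0,T]$. Then $\calP$ and $\calE$ are absolutely continuous, and for almost every $t$,
\begin{equation}\label{eq:flux}
\Big|\dot\calP-\int hq\,v\cdot\nb\phi\Big|+|\dot\calE|\le C\int wh|q|\,\big(\calU[q]+R^{-1}\big).
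\end{equation}
The constant $C$ depends only on $B$.
\end{proposition}

\begin{proof}
Write $qq$ for $q(x)q(y)$, and set $a(x,y)=(\phi(x)-\phi(y))_+$. Then $\min\{\phi(x),\phi(y)\}=\phi(x)-a$, and $a$ vanishes unless $|y|>\max\{|x|,R\}$. We have $\nb_xG=x_2^k(-K_2,K_1)$ and $\nb h=x_2^k\bfe_2$. So \eqref{eq:ker2} gives, for $|x|\le|y|$,
\begin{equation}\label{eq:M}
|\rd_{x_1}G|+|\nb_xG-K_1(0,y)\nb h(x)|\le C\calM,\qquad\calM:=x_2^k\frac{|x|}{|y|}\calK(x,y).
\end{equation}

\smallskip\noindent\textbf{The basic integral.}
We claim that $\calI:=\iint a\calM|qq|$ is bounded by the right side of \eqref{eq:flux}. Let $|y|>R$. If $|y|/2\le|x|\le|y|$, then $a\le Cw(y)|x-y|$, and so
\[
a\calM\le C\frac{w(y)h(y)}{|x-\bar y|}.
\]
The integral of $|q(x)|/|x-\bar y|$ in $x$ is at most $\calU[q](y)$. If $|x|<|y|/2$, we use $\phi(x)|x|^{k+1}\le R^{k+1}$ to get
\[
a\calM\le CR^{k+1}h(y)|y|^{-k-3}\le CR^{-1}w(y)h(y).
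\]
This proves the claim.

\smallskip\noindent\textbf{Impulse.}
Since $v\cdot\nb h=-\rd_1\psi$ and $\rd_{x_1}G$ is antisymmetric,
\[
\dot\calP-\int hq\,v\cdot\nb\phi=-\iint\phi(x)\,\rd_{x_1}G\,qq=-\iint a\,\rd_{x_1}G\,qq .
\]
By \eqref{eq:M}, this is bounded by $C\calI$.

\smallskip\noindent\textbf{Energy.}
Along two distinct trajectories, $\min\{\phi(x),\phi(y)\}G(x,y)$ is locally Lipschitz in time. The set where $|x|=|y|$ is null, and $G$ is invariant under horizontal translations. Differentiating in Lagrangian variables, we obtain
\[
\dot\calE=\iint_{\{|y|<|x|\}}(v\cdot\nb\phi)(x)\,G\,qq+\iint(\phi(x)-a)\,u(x)\cdot\nb_xG\,qq .
\]
By \eqref{eq:ker1} these integrals converge absolutely, with bounds uniform in time, so Fubini's theorem justifies the formula. The first is at most $C\int wh|q|\,\calU[q]$. In the second, the term with $\phi(x)$ vanishes, because $u\cdot\nb\psi=0$. By \eqref{eq:M}, the term with $a$ equals $-\mathcal R+O(\calI)$, where
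\[
\mathcal R=\iint a\,K_1(0,y)\,(u\cdot\nb h)(x)\,qq=\int_0^1\Big(\int_{\{\phi\le s\}}K_1(0,y)q(y)\Big)\Big(\int_{\{\phi>s\}}q\,u\cdot\nb h\Big)ds .
\]
The first factor is at most $C\calU[q](0)\le C$. By antisymmetry, the second equals
\[
-\iint_{\{\phi(x)>s\ge\phi(y)\}}\rd_{x_1}G\,qq .
\]
Hence $|\mathcal R|\le C\iint a|\rd_{x_1}G||qq|\le C\calI$.
\end{proof}

\section{Stability of wave trains}\label{sec:train}

In this section $C$ depends only on the waves and on $A$, while $C_R$ may also depend on $R$. The parameters are chosen in the order
\[
\eta\le\gamma/100,\qquad R_1,\qquad R=\max\{7R_1,\eta^{-1}\},\qquad\eps_0,\qquad\delta\le\eps_0 .
\]

\subsection{Moving frames and the bootstrap hypothesis}

Let $\theta_j(t)$ be the transport of $\bar q_j(\cdot-a_j\bfe_1)$ by the flow of $q$, and put $\rho=q-\sum_j\sigma_j\theta_j$. Then $\theta_j\ge0$ is equimeasurable with $\bar q_j$, and $\nrm{\rho(t)}_1\le\delta$.

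Let $g_j$ be the translate of $\arctan$ for which $\int\bar q_j\,g_j(x_1)=0$. Following \cite{JYZ}, define $p_j(t)$ by
\begin{equation}\label{eq:p}
\int\theta_j(t,x)\,g_j(x_1-p_j(t))=0 .
\end{equation}
Since $g_j'>0$, this determines a $C^1$ function with $p_j(0)=a_j$, and
\begin{equation}\label{eq:pdot}
(\dot p_j-c_j)\int\theta_j\,g_j'(x_1-p_j)=\int\theta_j\,g_j'(x_1-p_j)\,(u_1-c_j).
\end{equation}

The function $\Delta_j(t)=\nrm{\theta_j(t)-\bar q_j(\cdot-p_j(t)\bfe_1)}_1$ is continuous and vanishes at $t=0$. Suppose that $\nrm{\theta_j-\bar q_j(\cdot-s\bfe_1)}_1\le\eps'$ for some $s$. Then \eqref{eq:p} gives $|\int\bar q_j\,g_j(x_1+s-p_j)|\le2\eps'$. This integral is a strictly increasing function of $s-p_j$ that vanishes at zero. By the continuity of translations in $L^1$,
\begin{equation}\label{eq:mod}
\Delta_j\to0\quad\text{uniformly as}\quad\inf_s\nrm{\theta_j-\bar q_j(\cdot-s\bfe_1)}_1\to0 .
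\end{equation}

Our bootstrap hypothesis is
\begin{equation}\label{eq:B}\tag{B}
\sum_j\Delta_j(t)\le\eps_0\qquad\text{on }[0,T].
\end{equation}
If $k=1$, we consider only those $T$ for which $\nrm{x_2^2q}_1\le A$ on $[0,T]$.

\subsection{Consequences of the bootstrap hypothesis}

Put $f_j=\theta_j\one_{\{|x-p_j\bfe_1|\le R\}}$ and $U=\calU[q]+\sum_j\calU[f_j]$.

\begin{lemma}\label{lem:sep}
Given $\eta$, we can take $R_1$ large and $\eps_0$ small so that $\supp\bar q_j\subset B_{R_1}$ and, on $[0,T]$,
\begin{gather}
|\dot p_j-c_j|\le C\Big(\delta+\sum_i\Delta_i\Big)^{1/4},\label{eq:speed}\\
U\le C,\qquad U+|u|\le\eta\quad\text{when }\min_j|x-p_j\bfe_1|\ge R_1.\label{eq:U}
\end{gather}
Moreover the flow is separated, with $L=\delta^{-1}$, and $\ell\ge R$.
\end{lemma}

\begin{proof}
Let $q^{rem}=q-\sum_j\sigma_j\bar q_j(\cdot-p_j\bfe_1)$ and $\Delta=\delta+\sum_i\Delta_i$. Then $\nrm{q^{rem}}_\infty\le C$ and $\nrm{q^{rem}}_1\le\Delta$. If $k=1$, the moment bound and the Cauchy--Schwarz inequality give $\nrm{x_2q^{rem}}_1\le C\Delta^{1/2}$. By \eqref{eq:ker3},
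\[
\calU[q^{rem}]\le C\Delta^{1/4},\qquad\calU[f_j-\bar q_j(\cdot-p_j\bfe_1)]\le C_R\eps_0^{1/2}.
\]
Also $\calU[\bar q_j](x)\le C(1+|x|)^{-1}$ and $|u|\le C\calU[q]$. This proves \eqref{eq:U}.

The right side of \eqref{eq:pdot} vanishes when the solution is the single wave $\sigma_j\bar q_j$. Replacing $\theta_j$ by this wave's profile costs $C\Delta$. Replacing $u$ by its velocity then costs $C\Delta^{1/4}+C\delta$, as long as the gaps $p_{i+1}-p_i$ exceed $1/(2\delta)$. During that time \eqref{eq:speed} holds, so the gaps increase. Hence \eqref{eq:speed} holds on $[0,T]$. The last assertions follow for small $\eps_0$.
\end{proof}

From now on fix $j$ with $\sigma_j=1$, and use the coordinates and notation of Section \ref{sec:flux} with $p=p_j$. Decompose
\[
q=f_j+\theta^{wake}+\tilde q,\qquad\theta^{wake}=\theta_j\one_{\{R<|x|\le\ell(t)\}},
\]
and put $\lambda_j=\delta^{1/2}+\sum_{i>j}\Delta_i(T)$.

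\begin{lemma}\label{lem:foreign}
We have
\[
\sup_{[0,T]}\int\phi h|\tilde q|+\int_0^T\!\!\int wh|\tilde q|\,dm\,dt\le C_R\lambda_j .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:weights}, the region $|x|>\ell(t)$ contributes at most
\[
C_R\ell(0)^{-1/2}+C_R\int_0^\infty\ell^{-3/2}dt\le C_R\delta^{1/2}.
\]
In the region $|x|\le\ell(t)$ we have $|\tilde q|\le|\rho|+\sum_{i\ne j}\theta_i$. By Lemma \ref{lem:traj}(b), no particle of $\theta_i$ with $i<j$ enters it. Let $i>j$, so that $c_i>0$. A particle of $\theta_i$ that enters is then at distance more than $7R_1$ from its own center. By Lemma \ref{lem:traj}(a), at time $T$ it is still at distance more than $R_1$. Such particles carry mass at most $\Delta_i(T)$.

Thus the total mass of $|\rho|+\sum_{i\ne j}\theta_i$ that ever enters the region is at most $\lambda_j$. Now use \eqref{eq:weights}, and integrate along each trajectory by Lemma \ref{lem:traj}(c).
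\end{proof}

\subsection{Closing the bootstrap hypothesis}

\begin{proof}[Proof of Theorem \ref{thm:train}]
Define the nonnegative quantities
\[
J(t)=\int_0^t\!\!\int wh\,\theta^{wake}\,dm\,dt',\qquad J_0(t)=\int\phi h\,\theta^{wake}.
\]
Where $\theta^{wake}\ne0$ we have $U+|u|\le\eta$ by \eqref{eq:U}, and $x_1\le-|x|/4$ by Lemma \ref{lem:traj}(a). At such points
\[
v\cdot\nb\phi=-w\,v\cdot\frac x{|x|}\le-\Big(\frac{c_j}4-2\eta\Big)w\le-\frac{c_j}5w .
\]
Integrate \eqref{eq:flux} in time, using $R^{-1}\le\eta$ and Lemma \ref{lem:foreign}. This gives
\begin{equation}\label{eq:dyn}
\calP(t)\le\calP(0)-\Big(\frac{c_j}5-C\eta\Big)J+C_R\lambda_j,\qquad\calE(t)\ge\calE(0)-C\eta J-C_R\lambda_j .
\end{equation}

Next we compare with $f_j$, on whose support $\phi=1$. By \eqref{eq:ker1}, \eqref{eq:U} and Lemma \ref{lem:foreign},
\[
|\calP-P[f_j]-J_0|\le C_R\lambda_j,\qquad|\calE-E[f_j]|\le C\int\phi h\,|q-f_j|\,U\le C\eta J_0+C_R\lambda_j .
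\]
At $t=0$ we have $f_j=\bar q_j$ and $J_0=0$. The constants $C$ do not depend on $\eta$, $R_1$ or $R$. We can therefore fix $\eta$ so small that, with $I=J_0+\frac{c_j}{10}J$,
\[
P[f_j(t)]\le P[\bar q_j]-I+C_R\lambda_j,\qquad E[f_j(t)]\ge E[\bar q_j]-\frac{c_j}4I-C_R\lambda_j .
\]

Moreover $f_j\preceq\bar q_j$ and $\nrm{f_j-\bar q_j}_1\le\eps_0$. Take $\eps_0\le\eps_1$. By Lemma \ref{lem:var}, the $L^1$ distance from $f_j$ to the translates of $\bar q_j$ tends to zero with $\lambda_j$. This distance also bounds $\nrm{\theta_j-f_j}_1=\nrm{\bar q_j}_1-\nrm{f_j}_1$. By \eqref{eq:mod}, there is a nondecreasing function $\varpi$ with $\varpi(0+)=0$, independent of $\delta$, $q_0$ and $T$, such that
\[
\sup_{[0,T]}\Delta_j\le\varpi\Big(\delta^{1/2}+\sum_{i>j}\sup_{[0,T]}\Delta_i\Big).
\]

All indices $i>j$ also have $\sigma_i=1$. By descending induction on $j$, $\sup_{[0,T]}\Delta_j\to0$ as $\delta\to0$ for every right-moving wave, uniformly in $q_0$ and $T$. Reflection gives the same for the left-moving waves. So for small $\delta$, \eqref{eq:B} improves to $\sum_j\Delta_j\le\eps_0/2$. By continuity, \eqref{eq:B} holds for every admissible $T$. Decreasing $\delta$ further and using \eqref{eq:speed}, we obtain \eqref{eq:train}. The last assertion of (ii) follows from the conservation of impulse.
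\end{proof}

\section{Collisions of concentrated dipoles}\label{sec:coll}

In this section $k=0$ and $\Lambda=|\log\eps|$, and the vortices are labeled so that $c_1<\dots<c_N$. The explicit formula for $G$ gives
\begin{equation}\label{eq:K0}
|K|\le C|x-y|^{-1},\qquad|\nb K|\le C|x-y|^{-2},\qquad|K_2|\le Cx_2|x-y|^{-2}.
\end{equation}
Suppose that both heights are bounded and $|x-y|$ is bounded below. Then $G$ and each of its derivatives are $O(|x-y|^{-2})$, and $\nb K_2=O(|x-y|^{-3})$. Here derivatives may be taken in $x$ or $y$.

\subsection{Bootstrap hypotheses}

Since $\dot Z_j\to c_j\bfe_1$, there is $b\in(0,1)$ such that $|Z_i-Z_j|\ge2b\jt$ for $i\neq j$, and $2b\le Z_{j,2}\le1/(2b)$. Put $r_0=b/20$ and $\eta=\gamma/100$. Choose $R_1\ge2/b$ so large that $\sum_i|\Gamma_i||K(x,y^i)|\le\eta/2$ whenever $|x-y^i|\ge R_1/2$ for all $i$. Then choose $T_0$ such that
\[
|\dot Z_{j,1}-c_j|\le\eta/2,\qquad Z_{j+1,1}-Z_{j,1}\ge1001R_1\qquad\text{for }t\ge T_0 .
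\]
Let $r(t)$ be smooth and nondecreasing, equal to $r_0$ for $t\le T_0$ and to $3R_1$ for $t\ge T_0+1$. Let $\chi$ be smooth with $\one_{B(0,3)}\le\chi\le\one_{B(0,4)}$. Given curves $X_j$, set
\[
\chi_j(t,x)=\chi\Big(\frac{x-X_j(t)}{r(t)}\Big),\qquad f_j=\chi_j\omg .
\]
The windows $\supp\chi_j$ are small during the collision. Afterwards they are large enough to contain all the fluid that travels with each dipole.

Let $\theta_j(t)$ be the transport of $\theta_j^0$, and $\rho=\omg-\sum_j\sigma_j\theta_j$. The constants $\kappa\le\kappa_1\le1$ will be chosen below. Constants $C$ do not depend on $\kappa$, $\kappa_1$, $\eps$ or $T$, and $\eps$ is taken small last. We assume that there are $C^1$ curves $X_j$ on $[0,T]$ with
\begin{gather}
\int(x-X_j)f_j=0,\label{eq:H1}\tag{H1}\\
|X_{j,1}-Z_{j,1}|\le\eps\jt,\qquad|X_{j,2}-Z_{j,2}|\le\eps,\label{eq:H2}\tag{H2}\\
\calD_j:=\calS[\theta_j^*]-\calS[\chi_j\theta_j]\le\kappa_1\eps^2\Lambda.\label{eq:H3}\tag{H3}
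\end{gather}

At $t=0$, the left side of \eqref{eq:H1} is $\Gamma_j(Z_j(0)-X_j)+O(\eps^2)$ in $C^1$, as a function of $X_j$ near $Z_j(0)$. It has a zero $X_j(0)$ with $|X_j(0)-Z_j(0)|\le C\eps^2$, and then $\calD_j(0)\le A\eps^2$. By the implicit function theorem, the hypotheses hold for a short time.

By \eqref{eq:H2}, we have $b\le X_{j,2}\le1/b$, and different windows are at distance at least $\jt/C$. Also
\begin{equation}\label{eq:V}
\begin{aligned}
|V_{j,1}(X)-V_{j,1}(Z)|&\le C|X_{j,2}-Z_{j,2}|+C\jt^{-2}|X-Z|,\\
|V_{j,2}(X)-V_{j,2}(Z)|&\le C\jt^{-3}|X-Z|.
\end{aligned}
\end{equation}

\subsection{Consequences of the bootstrap hypotheses}

\subsubsection{Cores and debris}
Define
\[
\theta_j^{c}=\theta_j\one_{B(X_j,\sqrt\eps)},\qquad n_j=\nrm{\theta_j-\theta_j^c}_1,\qquad\varrho=\omg-\sum_j\sigma_j\theta_j^c .
\]
Then $f_j=\sigma_j\theta_j^c+\chi_j\varrho$.

\begin{lemma}\label{lem:debris}
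On $[0,T]$,
\begin{equation}\label{eq:debris}
n_j\le\frac{C\calD_j}\Lambda,\qquad\nrm\varrho_1\le C\kappa_1\eps^2,\qquad\sup_x\int\frac{|\varrho(y)|}{|x-y|}dy\le C\sqrt{\kappa_1},\qquad\int|x-X_j|^2\theta_j^c\le C\eps^2 .
\end{equation}
For $\varphi\in C^2(B(X_j,r_0))$,
\begin{equation}\label{eq:Taylor}
\Big|\int\sigma_j\theta_j^c\,\varphi-\Gamma_j\varphi(X_j)\Big|\le C\eps^2\nrm\varphi_{C^2}.
\end{equation}
If $2\sqrt\eps\le s\le1$ and $\min_i|x-X_i|\ge s$, then
\begin{equation}\label{eq:ufar}
\Big|u(x)-\sum_i\Gamma_iK(x,X_i)\Big|\le C\sqrt{\kappa_1}+C\sqrt\eps\,s^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tail} to $\chi_j\theta_j$. It gives $\int(1-\chi_j)\theta_j\le C\calD_j/\Lambda$, and a point $x_0$ at bounded distance from $X_j$. Since $s^2\le C\Lambda^{-1}\log(s/\eps)$ for $M\eps\le s\le C$, it also gives $\int|x-x_0|^2\chi_j\theta_j\le C\eps^2$. The windows are disjoint, so
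\[
\nrm{f_j-\sigma_j\chi_j\theta_j}_1\le\nrm\rho_1+\sum_{i\ne j}\int(1-\chi_i)\theta_i\le C\eps^2 .
\]
Now \eqref{eq:H1} yields $|X_j-x_0|\le C\eps$. Outside $B(X_j,\sqrt\eps)$ we therefore have $\log(|x-x_0|/\eps)\ge\Lambda/3$, and the bound on $n_j$ follows from Lemma \ref{lem:tail}. This gives the second and fourth bounds in \eqref{eq:debris} as well. The third follows from $\nrm\varrho_\infty\le C\eps^{-2}$, since the integral is at most $C(\nrm\varrho_1\nrm\varrho_\infty)^{1/2}$.

By \eqref{eq:H1}, $|\int(x-X_j)\theta_j^c|\le C\nrm\varrho_1$. Taylor's formula then gives \eqref{eq:Taylor}. Finally, \eqref{eq:ufar} follows from \eqref{eq:K0} and \eqref{eq:debris}.
\end{proof}

\subsubsection{Motion and self-energy of one core}
Define
\[
\mu_j(t)=\eps^2\jt^{-2}+\int_{\{|y-X_j|\ge3r(t)\}}\frac{|\varrho(y)|}{|y-X_j|^2}\,dy .
\]
By \eqref{eq:debris}, $\mu_j\le C\eps^2$.

\begin{lemma}\label{lem:laws}
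On $[0,T]$,
\begin{gather}
|\dot X_{j,1}-V_{j,1}(X)|\le C\eps^2,\qquad|\dot X_{j,2}-V_{j,2}(X)|\le C\mu_j,\label{eq:motion}\\
\big|\calS[f_j(t)]-\calS[f_j(0)]\big|\le C\eps^2+C\int_0^t\mu_j\,dt'.\label{eq:self}
\end{gather}
\end{lemma}

\begin{proof}
Write $f=f_j$ and $D_t=\rd_t+u\cdot\nb$. Let
\[
\Psi=\sum_{i\ne j}\Gamma_iG(\cdot,X_i),\qquad W=(\rd_2\Psi,-\rd_1\Psi),\qquad\beta=\int K_1(X_j,y)(1-\chi_j)\varrho\,dy .
\]
On the window, $\Psi$ and its spatial derivatives are $O(\jt^{-2})$. Also $|\beta|\le C\eps^2$.

\smallskip\noindent\textbf{Decomposition of the velocity.}
Define $\tilde u$ by $u=K[f]+W+\beta\bfe_1+\tilde u$. We claim that
\begin{equation}\label{eq:utilde}
\nrm{\tilde u}_{C^1(B(X_j,2r_0))}+\int|f||\tilde u|\le C\mu_j .
\end{equation}
Indeed,
\[
\tilde u(x)=\sum_{i\ne j}\big(K[\sigma_i\theta_i^c](x)-\Gamma_iK(x,X_i)\big)+\int\big(K(x,y)-K_1(X_j,y)\bfe_1\big)(1-\chi_j)\varrho\,dy .
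\]
By \eqref{eq:Taylor}, the sum is $O(\eps^2\jt^{-2})$ in $C^1$ on the window. For $x$ in the window and $|y-X_j|\ge3r$, \eqref{eq:K0} gives
\[
|K(x,y)-K_1(X_j,y)\bfe_1|\le C|y-X_j|^{-2}\big(1+|x-y|^{-1}\big).
\]
If $x\in B(X_j,2r_0)$, we also have $|\nb_xK|\le C|y-X_j|^{-2}$. Finally, by \eqref{eq:debris},
\begin{equation}\label{eq:pot}
\int\frac{|f(x)|}{|x-y|}\,dx\le C\qquad\text{if }|y-X_j|\ge2r_0 .
\end{equation}
These bounds prove \eqref{eq:utilde}.

On the support of $D_t\chi_j$ we have $\omg=\varrho$ and $|u|+|G[f]|\le C$. Hence
\begin{equation}\label{eq:cut}
\int|\omg||D_t\chi_j|\le C(1+|\dot X_j|)\mu_j .
\end{equation}

\smallskip\noindent\textbf{The center.}
Differentiating \eqref{eq:H1} gives
\[
\dot X_j\int f=\int f\big(K[f]+W+\beta\bfe_1+\tilde u\big)+\int(x-X_j)\,\omg\,D_t\chi_j .
\]
By antisymmetry, \eqref{eq:debris} and \eqref{eq:Taylor},
\[
\int fK[f]=\frac{\bfe_1}{2\pi}\iint\frac{x_2+y_2}{|x-\bar y|^2}f(x)f(y)=\Big(\frac{\Gamma_j^2}{4\pi X_{j,2}}+O(\eps^2)\Big)\bfe_1 .
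\]
Also $\int fW=\Gamma_jW(X_j)+O(\eps^2\jt^{-2})$ and $\int f=\Gamma_j+O(\eps^2)$. With \eqref{eq:utilde} and \eqref{eq:cut}, we first get $|\dot X_j|\le C$. Since $V_{j,2}(X)=W_2(X_j)=O(\jt^{-2})$, we then get \eqref{eq:motion}.

\smallskip\noindent\textbf{The energy.}
Let $\psi=G[f]$ and $\calH=E[f]+\int f\Psi$. We have $D_tf=\omg D_t\chi_j$. The field $K[f]+W$ is orthogonal to $\nb(\psi+\Psi)$, and $\int f\rd_1\psi=0$. Therefore
\[
\dot\calH=\int f\rd_t\Psi+\int(\psi+\Psi)\,\omg\,D_t\chi_j+\int f(\beta\bfe_1+\tilde u)\cdot\nb\Psi+\int f\,\tilde u\cdot\nb\psi .
\]
The first term is $\Gamma_j(\rd_t\Psi)(X_j)+O(\eps^2\jt^{-2})$, because all $\dot X_i$ are bounded. The second and third are $O(\mu_j)$.

The last term is $\iint\tilde u(x)\cdot\nb_xG\,f(x)f(y)$. When both points lie in $B(X_j,2r_0)$, we symmetrize and use
\[
|\tilde u(x)\cdot\nb_xG+\tilde u(y)\cdot\nb_yG|\le C\nrm{\tilde u}_{C^1(B(X_j,2r_0))}.
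\]
When $x$ lies outside this disk, the integral in $y$ is bounded by \eqref{eq:pot}. When only $y$ lies outside, it is bounded by the third estimate in \eqref{eq:debris}. In view of \eqref{eq:utilde},
\begin{equation}\label{eq:Hdot}
\dot\calH=\Gamma_j(\rd_t\Psi)(X_j)+O(\mu_j).
\end{equation}

The corresponding quantity for a point vortex is $\calH^0=\frac{\Gamma_j^2}{4\pi}\log(2X_{j,2})+\Gamma_j\Psi(t,X_j)$. Its gradient in $X_j$ is $\Gamma_j(-V_{j,2},V_{j,1})$. Hence
\[
\dot\calH^0=\Gamma_j(\rd_t\Psi)(X_j)-\Gamma_jV_{j,2}(\dot X_{j,1}-V_{j,1})+\Gamma_jV_{j,1}(\dot X_{j,2}-V_{j,2}).
\]
By \eqref{eq:motion} and \eqref{eq:Hdot}, $|\dot\calH-\dot\calH^0|\le C\mu_j$. On the other hand $E[f]=\calS[f]+\frac1{4\pi}\iint\log|x-\bar y|\,f(x)f(y)$, and $|\log|x-\bar y||\le C/|x-y|$ on the window. So \eqref{eq:debris} and \eqref{eq:Taylor} give $\calH-\calH^0=\calS[f]+O(\eps^2)$. This proves \eqref{eq:self}.
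\end{proof}

\subsubsection{Where the debris goes}

\begin{lemma}\label{lem:where}
If $\kappa_1$ is small enough, then $\int_0^T\mu_j\,dt\le C\eps^2$. Moreover, for $i\ne j$, we have $\chi_j\theta_i=0$ on $[0,T]$ unless $c_i/c_j>1$.
\end{lemma}

\begin{proof}
\textbf{During the collision.}
Let $x(t)$ be a trajectory with $s\le|x-X_j|\le r_0$. The singular part of $K(x,X_j)$ is orthogonal to $x-X_j$. The rest of $\sum_i\Gamma_iK(x,X_i)$ is Lipschitz in $x$ and equals $V_j(X)$ at $x=X_j$. By \eqref{eq:ufar} and \eqref{eq:motion},
\[
\frac d{dt}|x-X_j|\le C_1\big(|x-X_j|+\sqrt{\kappa_1}+\sqrt\eps\,s^{-2}\big).
\]
Take $s=\frac12r_0e^{-3C_1T_0}$ and $\kappa_1\le s^2$. For small $\eps$ the right side is at most $3C_1|x-X_j|$. Therefore $\supp\theta_j\subset B(X_j,r_0)$ for $t\le\min\{T,T_0\}$, and $\chi_j\theta_i=0$ at these times. The interval $[0,T_0+1]$ contributes at most $C\eps^2$ to $\int\mu_j\,dt$.

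\smallskip\noindent\textbf{After the collision.}
Suppose $T>T_0$, and put $p_j=X_{j,1}$. By \eqref{eq:H2}, \eqref{eq:V}, \eqref{eq:ufar} and \eqref{eq:motion}, the flow is separated on $[T_0,T]$ with $L=1000R_1$, provided $\kappa_1$ is small. This fixes $\kappa_1$. At time $T_0$, each $\theta_i$ is supported within $R_1$ of $p_i\bfe_1$. The $j$-th window lies within $13R_1\le\ell$ of $p_j\bfe_1$. So the assertion on $\chi_j\theta_i$ follows from Lemma \ref{lem:traj}(b) and its reflection.

For $t\ge T_0+1$, the integral in $\mu_j$ is at most
\[
C\int_{\{|y-p_j\bfe_1|\ge7R_1\}}|y-X_j|^{-2}\Big(|\rho|+\sum_i(\theta_i-\theta_i^c)\Big)dy .
\]
The part of $\theta_i-\theta_i^c$ that lies within $7R_1$ of $p_i\bfe_1$ contributes $O(\eps^2\jt^{-2})$ if $i\ne j$, and nothing if $i=j$. The remaining part is carried by particles of $\theta_i$ that reach distance $7R_1$ from $p_i\bfe_1$ at some time in $[T_0,T]$. By Lemma \ref{lem:traj}(a), their total mass is at most $n_i(T)\le C\eps^2$. Also $\nrm\rho_1\le\eps^2$. By Lemma \ref{lem:traj}(c), the time integral of the weight along each trajectory is bounded. This gives $\int_0^T\mu_j\,dt\le C\eps^2$.
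\end{proof}

\subsection{Closing the bootstrap hypotheses}

\begin{proof}[Proof of Theorem \ref{thm:scatter}]
\textbf{Closing \eqref{eq:H3}.}
A function supported in a window, with bounded mass and of size $O(\eps^{-2})$, has logarithmic potential $O(\Lambda)$ there. By Lemma \ref{lem:where} and \eqref{eq:debris},
\[
\big|\calS[f_j]-\calS[\chi_j\theta_j]\big|\le C\Lambda\nrm{f_j-\sigma_j\chi_j\theta_j}_1\le C\kappa\eps^2\Lambda+C\sum_{i:\,c_i/c_j>1}\calD_i .
\]
Combine this with \eqref{eq:self}, Lemma \ref{lem:where} and $\calD_i(0)\le A\eps^2$. We obtain
\[
\calD_j(t)\le C(1+\kappa\Lambda)\eps^2+C\sum_{i:\,c_i/c_j>1}\calD_i(t).
\]
By induction, starting from the fastest vortex in each direction, $\calD_j\le C(1+\kappa\Lambda)\eps^2$ for all $j$. Choose $\kappa$, and then $\eps_0$, so that this is at most $\frac12\kappa_1\eps^2\Lambda$.

\smallskip\noindent\textbf{Closing \eqref{eq:H2}.}
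Let $e(t)=\max_j\big(|X_{j,2}-Z_{j,2}|+\jt^{-1}|X_{j,1}-Z_{j,1}|\big)$ and $\bar e(t)=\eps^2+\int_0^t\langle s\rangle^{-2}e(s)\,ds$. By \eqref{eq:V}, \eqref{eq:motion} and Lemma \ref{lem:where}, we have $|X_{j,2}-Z_{j,2}|\le C\bar e(t)$. It follows that
\[
|X_{j,1}-Z_{j,1}|\le C\eps^2\jt+C\int_0^t\big(\bar e(s)+\langle s\rangle^{-1}e(s)\big)ds\le C\jt\,\bar e(t).
\]
So $e\le C\bar e$, and Gronwall's inequality gives $e\le C\eps^2$. This improves \eqref{eq:H2}.

\smallskip\noindent\textbf{Extending \eqref{eq:H1}.}
By \eqref{eq:debris}, the derivative of the left side of \eqref{eq:H1} with respect to $X_j$ is $-\Gamma_j\mathrm{Id}+O(\eps^2)$. The implicit function theorem extends $X_j$ beyond $T$, and \eqref{eq:H2}, \eqref{eq:H3} persist by continuity. Since $\dot X_j$ is bounded, the hypotheses also pass to the endpoint of any bounded interval on which they hold. So they hold on $[0,\infty)$.

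\smallskip\noindent\textbf{Conclusion.}
Estimate \eqref{eq:sc-a} follows from $e\le C\eps^2$, \eqref{eq:V} and \eqref{eq:motion}. Estimate \eqref{eq:sc-b} follows from \eqref{eq:debris}.

For \eqref{eq:sc-c} we use the stability estimate of Yan and Yao \cite{YY}. If $0\le F\le A$ has compact support, $\supp F^*\subset B(0,A)$ and $\int F\ge\Gamma/2>0$, then
\[
\inf_z\nrm{F-F^*(\cdot-z)}_1^2\le C(A,\Gamma)\big(\calS[F^*]-\calS[F]\big).
\]
Both sides are invariant under mass-preserving dilations, so this applies to $f=\chi_j\theta_j$. We have $f^*\le\theta_j^*$, and the logarithmic kernel is positive on $\supp\theta_j^*$. Hence $\calS[f^*]-\calS[f]\le\calD_j\le\eps^2\Lambda$. Finally, $\nrm{\theta_j^*-f^*}_1$ and $\nrm{\omg-\sum_j\sigma_j\chi_j\theta_j}_1$ are $O(\eps^2)$.
\end{proof}

\subsection{Head-on collisions}

\begin{proof}[Proof of Corollary \ref{cor:headon}]
Put $\lambda=|\Gamma_2|/\Gamma_1\ne1$, $s=Z_{1,1}-Z_{2,1}$ and $\zeta_j=Z_{j,2}$. The system \eqref{eq:PV} conserves
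\[
\Pi=\zeta_1-\lambda\zeta_2,\qquad H=\log\zeta_1+\lambda^2\log\zeta_2-\lambda\log\Big(1+\frac{4\zeta_1\zeta_2}{s^2+(\zeta_1-\zeta_2)^2}\Big).
\]
For fixed $\Pi$ it is a planar Hamiltonian system in $(s,\zeta_2)$, with Hamiltonian proportional to $H$. The map $(y_1,y_2)\mapsto(y_1-\lambda y_2,\log y_1+\lambda^2\log y_2)$ is a local diffeomorphism. By Sard's theorem, its value is a regular value of $(\Pi,H)$ for almost every $(y_1,y_2)$.

Fix such a pair. On the corresponding level set, $\zeta_1=y_1+\lambda(\zeta_2-y_2)$, $\zeta_2>y_2$ and
\[
s^2=F(\zeta_2):=\frac{4\zeta_1\zeta_2}{(\zeta_1/y_1)^{1/\lambda}(\zeta_2/y_2)^\lambda-1}-(\zeta_1-\zeta_2)^2 .
\]
We have $F\to+\infty$ as $\zeta_2\downarrow y_2$. Since $\lambda\ne1$, we have $F\to-\infty$ as $\zeta_2\to\infty$. Let $\zeta_*$ be the first zero of $F$. The curve $\{s^2=F(\zeta_2),\ y_2<\zeta_2\le\zeta_*\}$ is connected and contains no equilibrium, so it is a single orbit. At both of its ends $\zeta_j\to y_j$ and
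\[
\dot s\to\frac{\Gamma_1}{4\pi y_1}+\frac{|\Gamma_2|}{4\pi y_2}>0 .
\]
Hence the orbit exists for all $t\in\bbR$, runs from $s=-\infty$ to $s=+\infty$, and scatters in both time directions. Apply Theorem \ref{thm:scatter} to $\omg(t)$ and to the solution $-\omg(-t)$.
\end{proof}

\end{document}
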